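\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\T}{\mathcal{T}}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\PMF}{\mathcal{PMF}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\Surf}{Surf}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem*{problem}{Problem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[The Wolff--Denjoy theorem in Teichm\"uller space]{Boundary maps for measured foliations and the Wolff--Denjoy theorem in Teichm\"uller space}
\author{Claude}
\date{Autonomous unpublished manuscript}

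\begin{document}

\begin{abstract}
We prove a Wolff--Denjoy theorem for all holomorphic self-maps of Teichm\"uller space. Such a map either has a fixed point, or it sends every horoball of some measured foliation into itself, at the sharp rate given by its minimal displacement. Karlsson had obtained invariant horoballs under a unique ergodicity hypothesis. For the proof, we adapt the puncture-forgetting map of Kahn and Park to arbitrary holomorphic maps between Teichm\"uller spaces, and we establish a concavity property of the resulting boundary map. As applications, we show that the minimal displacement equals the rate of escape, and we characterize the maps with exactly one fixed point by the absence of an obstruction. We also show by example that orbits need not converge and that Thurston's spectral theorem does not extend to all holomorphic self-maps.
\end{abstract}

\maketitle
\tableofcontents

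\section{Introduction}
By the theorem of Wolff and Denjoy, a holomorphic self-map of the disk without fixed points singles out a boundary point: every horodisk at that point is mapped into itself, and every orbit converges to it. Holomorphic self-maps of Teichm\"uller space appear in the classification of surface homeomorphisms, in the hyperbolization of $3$-manifolds, and in complex dynamics. Each of these families has its own theory, but much less is known about an arbitrary holomorphic self-map. The usual convexity arguments are unavailable, and the map need not extend continuously to the boundary. In this article, we attach a discontinuous map of measured foliations to every holomorphic map between Teichm\"uller spaces, following the treatment of puncture-forgetting maps by Kahn and Park \cite{KP26}. We then use it to prove the Wolff--Denjoy theorem in Teichm\"uller space.

\subsection*{The Wolff--Denjoy problem}
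Let $S$ be an oriented surface of genus $g$ with $n$ punctures, where $3g-3+n\ge1$. Let $\T=\T(S)$ be its Teichm\"uller space, with the Teichm\"uller metric $d$, and let $\MF=\MF(S)$ be its space of measured foliations, including $0$. We write $\pair{F}{G}$ for the intersection number and $\EL(F;X)$ for the extremal length of $F$ on $X\in\T$. The \emph{horoballs} of a non-zero $F\in\MF$ are the sublevel sets of $\EL(F;-)$.

\begin{problem}
Let $\sigma\colon\T\to\T$ be a holomorphic map without fixed points. Is there a measured foliation each of whose horoballs is mapped into itself? Where do the orbits of $\sigma$ accumulate?
\end{problem}

The following results in this direction were known.
\begin{enumerate}
\item For mapping classes, the answer is part of the Nielsen--Thurston classification \cite{Thu88,Ber78}.
\item For skinning maps \cite{McM90} and pullback maps of branched coverings \cite{DH93,Sel12}, the failure to have a fixed point is explained by a topological obstruction; see \cite{HSS09,vS26} for entire maps. The proofs use the topological origin of $\sigma$.
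\item The general problem was taken up by Karlsson \cite{Kar14}. If $\sigma$ has unbounded orbits, he finds a point of the Gardiner--Masur boundary that governs the top growth rate of extremal lengths. \emph{If that point is uniquely ergodic}, he obtains invariant horoballs and the convergence of orbits. Without this hypothesis, the limit set is known to lie in a ``star at infinity''; see \cite[Section 4]{Kar23}. Random compositions are treated in \cite{GK20}.
\item There are general theorems of Wolff type for bounded convex domains \cite{Aba88}. For metric spaces with a weak form of non-positive curvature, Gaubert and Vigeral proved one with the sharp rate \cite{GV12}. In genus at least two, Teichm\"uller space satisfies neither hypothesis \cite{Mar18,Mas75}.
\end{enumerate}

We solve the problem with no assumption on $\sigma$. Define the \emph{minimal displacement} of $\sigma$ by
\[
 \delta=\delta(\sigma):=\inf_{X\in\T}d(X,\sigma X).
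\]

\begin{theorem}\label{theorem:WD}
Let $\sigma\colon\T\to\T$ be a holomorphic map without fixed points. Then there is a non-zero $F\in\MF$ such that
\begin{equation}\label{eqn:Wolff}
 \EL(F;\sigma X)\le e^{-2\delta}\,\EL(F;X)\qquad\text{for all }X\in\T.
\end{equation}
Moreover, the following hold for every such $F$ and every $X\in\T$.
\begin{enumerate}
\item The orbit $(\sigma^kX)_{k\ge0}$ eventually leaves every compact set, and each of its accumulation points $[G]$ in the Thurston boundary satisfies $\pair{F}{G}=0$.
\item The rate of escape $\lim_{k\to\infty}d(X,\sigma^kX)/k$ is equal to $\delta$.
\item If $\pair{F}{\alpha}>0$, then $\EL(\alpha;\sigma^kX)^{1/k}\to e^{2\delta}$.
\item If $d(X,\sigma X)=\delta$, then $\sigma$ restricts to a hyperbolic automorphism of the Teichm\"uller disk determined by $X$ and $F$.
\end{enumerate}
\end{theorem}

By Kerckhoff's formula, the constant in \eqref{eqn:Wolff} cannot be lowered. Thus \eqref{eqn:Wolff} is the minimax identity
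\[
 \max_{F\neq0}\ \inf_{X}\ \frac{\EL(F;X)}{\EL(F;\sigma X)}
 =\inf_{X}\ \max_{F\neq0}\ \frac{\EL(F;X)}{\EL(F;\sigma X)}.
\]
The statement (3) refines Karlsson's theorem, which has a Gardiner--Masur boundary point in place of $F$ and the rate of escape in place of $\delta$.

\subsection*{Boundary maps for measured foliations}
For the map $\pi$ that forgets a puncture, Kahn and Park push a measured foliation $F$ forward by taking an infimum, and they prove that this infimum comes from a measured foliation $\Phi(F)$. Their map $\Phi$ is only semi-continuous and is often zero. Nevertheless it determines the images of horoballs, since
\begin{equation}\label{eqn:KP}
 \EL(\Phi(F);Y)=\inf_{\pi(X)=Y}\EL(F;X),
\end{equation}
and when $\Phi(F)\ne0$ the Teichm\"uller rays generated by $F$ lose only a bounded amount of distance under $\pi$ \cite[Theorem 1]{KP26}. A general holomorphic map does not act on curves, so we take \eqref{eqn:KP} as the model for our definition.

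Every $F\in\MF$ is a sum $F_1+\dots+F_m$ of its indecomposable \emph{components} (Section \ref{subsec:components}). For an indecomposable $G$, the \emph{weight} $w_G(F)$ is the number $a$ for which $aG$ is a component of $F$, and it is $0$ if there is no such number. We write $F\preceq F'$ if $w_G(F)\le w_G(F')$ for all $G$. For $\alpha\in\MF$, $X\in\T$ and $u\in(0,\infty)^m$, set
\[
 Q_F(\alpha):=\sum_{j}\pair{F_j}{\alpha}^2,\qquad
 \|Q_F\|_X:=\max_{\alpha\ne0}\frac{Q_F(\alpha)}{\EL(\alpha;X)},\qquad
 F^u:=\sum_j u_j^{-1/2}F_j.
\]
If $F$ is indecomposable, then $\|Q_F\|_X=\EL(F;X)$. Given a holomorphic map $\sigma\colon\T(S)\to\T(S')$, we define a functional $\varphi_\sigma(F)$ on $\MF(S')$ by
\begin{equation}\label{eqn:functional}
 \varphi_\sigma(F)(\alpha):=\inf_{X\in\T(S)}\|Q_F\|_X\,\EL(\alpha;\sigma X).
\end{equation}

\begin{theorem}\label{theorem:boundary}
There is a unique map $\Phi_\sigma\colon\MF(S)\to\MF(S')$ such that $Q_{\Phi_\sigma(F)}=\varphi_\sigma(F)$ for all $F$. It commutes with scaling and preserves $\preceq$, and $\Phi_{\sigma'\circ\sigma}=\Phi_{\sigma'}\circ\Phi_\sigma$. For $F\neq0$, the following hold.
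\begin{enumerate}
\item These conditions are equivalent:
\begin{enumerate}
\item $\Phi_\sigma(F)\ne0$;
\item for some, or equivalently every, Teichm\"uller ray $(X_t)$ generated by $F$, the function $t-d(\sigma X_0,\sigma X_t)$ is bounded;
\item there is $G\ne0$ with $\EL(G;\sigma X)\le\EL(F;X)$ for all $X$.
\end{enumerate}
\item \textup{(Theorem \ref{thm:concave})} For every indecomposable $G$, the function $u\mapsto w_G(\Phi_\sigma(F^u))^{-2}$ is either identically infinite, or finite and concave.
\end{enumerate}
\end{theorem}

The statement (1) is an analogue of Julia's lemma. For $\sigma=\pi$, condition (c) is equivalent to $\Phi(F)\neq0$ by \eqref{eqn:KP}. Hence, as a by-product, the first two properties in \cite[Question 1]{KP26} are equivalent.

The statement (2) is where we use more about $\sigma$ than the fact that it is $1$-Lipschitz. It implies that, for each $F$, the set of points $X$ violating \eqref{eqn:Wolff} is empty or weakly contractible (Proposition \ref{prop:contractible}). If none of these sets were empty, we could choose a point of each, continuously in $[F]$. A degree argument would then give an $F$ whose chosen point is moved by $\sigma$ straight toward $F$, and such a point satisfies \eqref{eqn:Wolff}.

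\subsection*{Obstructions}
Thurston's criterion for pullback maps says that the obstruction to a fixed point is a weighted multicurve whose weights do not decrease under pullback \cite{DH93}. The map $\Phi_\sigma$ gives a criterion of the same form for every holomorphic self-map.

\begin{theorem}\label{theorem:obstruction}
For a holomorphic map $\sigma\colon\T\to\T$, the following are equivalent.
\begin{enumerate}
\item $\sigma$ has exactly one fixed point.
\item No non-zero $F\in\MF$ has all of its horoballs mapped into themselves.
\item No non-zero $F\in\MF$ satisfies $\Phi_\sigma(F)\succeq F$.
\end{enumerate}
If these conditions fail, then $e^\delta$ is the largest $\lambda$ such that $\Phi_\sigma(F)\succeq\lambda F$ for some $F\ne0$.
\end{theorem}

\subsection*{Limit sets and growth rates}
If the foliation $F$ in Theorem \ref{theorem:WD} is filling and uniquely ergodic, then every orbit converges to $[F]$. In general there is no convergence, and the limit set need not even lie in a simplex of measures. Also, for a mapping class every curve has an exponential growth rate, by Thurston's spectral theorem \cite[Theorem 5]{Thu88}. For holomorphic maps, the hypothesis $\pair F\alpha>0$ in Theorem \ref{theorem:WD}-(3) is needed for the limit to exist.

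\begin{theorem}\label{theorem:example}
Let $S$ be closed of genus at least two, and let $\gamma$ be a non-separating simple closed curve. There is a holomorphic map $\sigma\colon\T\to\T$ with $\delta>0$ such that the following hold.
\begin{enumerate}
\item The foliations satisfying \eqref{eqn:Wolff} are the multiples of $\gamma$.
\item Every orbit accumulates, in the Thurston boundary, at every essential simple closed curve disjoint from $\gamma$.
\item For every such curve $\beta\neq\gamma$ and every $X$, the sequence $\EL(\beta;\sigma^kX)^{1/k}$ has no limit.
\end{enumerate}
\end{theorem}

\subsection*{Notations}
The following symbols are used throughout.

$\PMF$: the sphere of projective classes $[F]$ of non-zero measured foliations.

$\ell(F;X)$: the hyperbolic length of $F$ on $X$.

$\Hb$: the \emph{right} half-plane $\{\re\zeta>0\}$.

$\rho$: the hyperbolic metric on $\Hb$ with $\rho(1,e^{2t})=|t|$, and also the maximum metric on $\Hb^m$.

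$[\mu]$: the point of $\T$ given by a Beltrami differential $\mu$ on a fixed base surface.

$\mathbf 1$: the vector $(1,\dots,1)$. Inequalities between vectors are coordinatewise.

\section{Ends of slow paths}\label{sec:paths}

In this section, we assign a measured foliation to every $1$-Lipschitz path in $\T$ (Proposition \ref{prop:end}), and we compute from it the decay of extremal lengths along the path (Proposition \ref{prop:short}). We begin with the results that we quote.

\subsection{Extremal length and Teichm\"uller rays}
Two measured foliations $F$ and $H$ \emph{fill} if $\pair F\alpha+\pair H\alpha>0$ for all non-zero $\alpha\in\MF$. Taking horizontal and vertical foliations gives a homeomorphism from the space of non-zero integrable holomorphic quadratic differentials onto the space of filling pairs \cite{GM91}. Let $\Surf(F,H)\in\T$ be the surface carrying the differential that corresponds to $(F,H)$. For $F\ne0$ and $X\in\T$, there is a unique $H_{F,X}$ with $\Surf(F,H_{F,X})=X$, and it depends continuously on $(F,X)$ \cite{HM79}.

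Extremal length is continuous on $\MF\times\T$ and quadratic under scaling. By \cite{GM91} and \cite{Ker80},
\begin{gather}
 \EL(F;X)=\pair{F}{H_{F,X}}=\max_{\alpha\ne0}\frac{\pair F\alpha^2}{\EL(\alpha;X)},\label{eqn:GM}\\
 e^{2d(X,Y)}=\max_{\alpha\ne0}\frac{\EL(\alpha;X)}{\EL(\alpha;Y)}.\label{eqn:Ker}
\end{gather}
Each function $\EL(\alpha;-)$ is plurisubharmonic on $\T$ \cite{LS17,Miy17}. The metric $d$ is the Kobayashi metric \cite{Roy71}, so holomorphic maps between Teichm\"uller spaces, or from $(\Hb^m,\rho)$ to $\T$, are $1$-Lipschitz.

The \emph{ray generated by $F$ from $X$} is $X_t=\Surf(e^{2t}F,H_{F,X})$, $t\ge0$. It is a unit speed geodesic, and $\EL(F;X_t)=e^{-2t}\EL(F;X)$. By Teichm\"uller's theorems, two distinct points are joined by exactly one geodesic segment, and this segment lies on such a ray.

\begin{lem}\label{lem:direction}
Let $X\ne Y$. We have $\EL(F;Y)=e^{-2d(X,Y)}\EL(F;X)$ for a non-zero $F$ if and only if $Y$ lies on the ray generated by $F$ from $X$. The class $[F]$ with this property is unique and depends continuously on $(X,Y)$.
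\end{lem}
\begin{proof}
This is standard. By \eqref{eqn:Ker}, the equality forces $\log\EL(F;-)$ to decrease at the maximal rate $2$ along the segment from $X$ to $Y$. By Gardiner's variational formula \cite{Gar84}, the differential on $X$ with horizontal foliation $F$ is then a positive multiple of the differential that defines the segment. This gives the equivalence and the uniqueness. Continuity follows from uniqueness and the compactness of $\PMF$.
\end{proof}

We call $[F]$ the \emph{direction} from $X$ to $Y$.

\subsection{Components and weights}\label{subsec:components}
A non-zero measured foliation is \emph{indecomposable} if it is a weighted simple closed curve, or an ergodic transverse measure on a minimal foliation of a subsurface. A \emph{system} is a finite family of indecomposable foliations that are pairwise non-proportional and have pairwise zero intersection numbers. Non-negative linear combinations of a system are measured foliations, and intersection numbers are linear in the coefficients. Every measured foliation is the sum of a unique system, whose members are its \emph{components}; see \cite{Wal19}.

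\begin{lem}[{\cite{Iva01}, \cite[Section 6]{Wal14}}]\label{lem:Ivanov}
For every system $F_1,\dots,F_m$, there is a sequence $(\alpha_k)$ in $\MF$ such that $\pair{F_1}{\alpha_k}=1$ and $\pair{F_j}{\alpha_k}\to0$ for all $j>1$.
\end{lem}

\begin{lem}\label{lem:weight}
For $F\in\MF$ and an indecomposable $G$, we have
\[
 w_G(F)^2=\inf\{Q_F(\alpha):\pair G\alpha=1\}.
\]
Hence $F\preceq F'$ if and only if $Q_F\le Q_{F'}$. In particular, $Q_F$ determines $F$.
\end{lem}
\begin{proof}
The inequality $\le$ is clear. If $\pair GF>0$, then a multiple of $F$ is an admissible $\alpha$, and both sides vanish. If $\pair GF=0$, then $G$ and the components of $F$ not proportional to $G$ form a system, to which we apply Lemma \ref{lem:Ivanov}.
\end{proof}

\subsection{Slow paths}
\begin{defn}[Slow path, end]
A \emph{slow path} is a $1$-Lipschitz map $t\mapsto Y_t$ from $[0,\infty)$ to $\T$. It has \emph{end} $E\in\MF$ if $e^{-2t}\EL(\alpha;Y_t)\to Q_E(\alpha)$ for all $\alpha\in\MF$.
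\end{defn}

By \eqref{eqn:Ker}, along a slow path $e^{-2t}\EL(\alpha;Y_t)$ is non-increasing and $e^{2t}\EL(\alpha;Y_t)$ is non-decreasing. The ends of rays were computed by Walsh.

\begin{thm}[{\cite[Theorem 1]{Wal19}}]\label{thm:Walsh}
Let $(X_t)$ be the ray generated by $F$ from $X$, and let $F_1,\dots,F_m$ be the components of $F$. Then, for all $\alpha\in\MF$,
\[
 \lim_{t\to\infty}e^{-2t}\EL(\alpha;X_t)=\sum_{j}\frac{\pair{F_j}{\alpha}^2}{\pair{F_j}{H_{F,X}}}.
\]
\end{thm}

Fix $F=F_1+\dots+F_m\neq0$. For $X\in\T$ and $u\in(0,\infty)^m$, define
\begin{equation}\label{eqn:R}
 c_j(X):=\pair{F_j}{H_{F,X}},\qquad
 R(X,u):=\Surf\Big(\sum_j\frac{c_j(X)}{u_j}F_j,\ H_{F,X}\Big).
\end{equation}
Since $F$ and $H_{F,X}$ fill, the numbers $c_j(X)$ are positive and the pair in \eqref{eqn:R} fills. The maps $c=(c_j)$ and $R$ are continuous. By \eqref{eqn:GM} and Theorem \ref{thm:Walsh}, they have the following properties.
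\begin{enumerate}
\item[(R1)] $R(X,c(X))=X$ and $\sum_jc_j(X)=\EL(F;X)$.
\item[(R2)] The path $t\mapsto R(X,e^{-2t}u)$ is a Teichm\"uller ray with end $F^u$.
\end{enumerate}
In particular, the ray generated by $F$ from $X$ has end $F^{c(X)}$, and $F=F^{\mathbf 1}$ is itself the end of a ray.

The next proposition is essentially Walsh's description of the Busemann points of $\T$ \cite{Wal19}. We derive the form we need from Theorem \ref{thm:Walsh}.

\begin{prop}\label{prop:end}
Every slow path $(Y_t)$ has an end $E$. We have $E\ne0$ if and only if $t-d(Y_0,Y_t)$ is bounded. For all $X\in\T$,
\begin{equation}\label{eqn:Busemann}
 \lim_{t\to\infty}e^{2d(X,Y_t)-2t}=\|Q_E\|_X.
\end{equation}
\end{prop}
\begin{proof}
Let $Q$ be the pointwise limit of $e^{-2t}\EL(-;Y_t)$. The function $t-d(Y_0,Y_t)$ is non-decreasing. If it is unbounded, then $Q=0$ by \eqref{eqn:Ker}, and we take $E=0$.

Suppose that it is bounded, and fix $s\ge0$. For large $t$, let $G_t$ represent the direction from $Y_s$ to $Y_t$, with $\EL(G_t;Y_s)=1$. Along a sequence $t\to\infty$, we have $G_t\to G^s\ne0$. Let $(Z_r)$ be the ray generated by $G^s$ from $Y_s$, and let $E^s$ be its end. The point $Z_r$ is the limit of the points at distance $r$ from $Y_s$ on the segments $[Y_s,Y_t]$. Hence $d(Z_r,Y_t)\le t-s-r+o(1)$ along the sequence, and \eqref{eqn:Ker} gives $\EL(-;Z_r)\ge e^{2(s+r)}Q$. Letting $r\to\infty$, we obtain
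\begin{equation}\label{eqn:squeeze}
 Q\le e^{-2s}Q_{E^s}\le e^{-2s}\EL(-;Y_s).
\end{equation}
Next, \eqref{eqn:GM} gives $\pair{G_t}{-}^2\le e^{-2d(Y_s,Y_t)}\EL(-;Y_t)$. Since $t-d(Y_s,Y_t)$ is bounded in $t$, there is a constant $C_s$ with
\[
 Q_{G^s}\le\pair{G^s}{-}^2\le C_sQ\le C_sQ_{E^0}.
\]
Thus $Q\ne0$. By Lemma \ref{lem:weight}, every component of $G^s$, and hence of $E^s$, is proportional to one of the components $E^0_1,\dots,E^0_p$ of $E^0$. So all the functions $Q_{E^s}$ lie in the cone generated by the $\pair{E^0_i}{-}^2$. This cone is finitely generated, hence closed, and $e^{-2s}Q_{E^s}\to Q$ as $s\to\infty$ by \eqref{eqn:squeeze}. Therefore $Q=Q_E$ for a non-negative combination $E$ of the $E^0_i$.

In both cases $Q_E$ is continuous. By Dini's theorem, the convergence to $Q_E$ is uniform on the compact set $\{\alpha:\EL(\alpha;X)=1\}$. Now \eqref{eqn:Busemann} follows from \eqref{eqn:Ker}.
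\end{proof}

\begin{prop}\label{prop:short}
Let $(Y_t)$ be a slow path with end $E$, and let $F_1,\dots,F_m$ be the components of $F\neq0$. Then, as $t\to\infty$,
\[
 e^{2t}\EL(F;Y_t)\ \nearrow\ \sum_jw_{F_j}(E)^{-2}\in(0,\infty].
\]
\end{prop}
For geodesic rays, compare \cite{Wal19,LQ25}.
\begin{proof}
Write $w_j=w_{F_j}(E)$. If all $w_j$ are positive, then the Cauchy--Schwarz inequality gives
\[
 \pair F\alpha^2\le\Big(\sum_jw_j^{-2}\Big)Q_E(\alpha)\le\Big(\sum_jw_j^{-2}\Big)e^{-2t}\EL(\alpha;Y_t).
\]
By \eqref{eqn:GM}, we get $e^{2t}\EL(F;Y_t)\le\sum_jw_j^{-2}$. This bound is trivial if some $w_j$ vanishes.

For the lower bound, Theorem \ref{thm:Walsh} and monotonicity show that $\pair{F_j}{\alpha}^2/c_j(X)\le\EL(\alpha;X)$ for all $\alpha$ and $X$. Hence $\EL(F_j;X)\le c_j(X)$, and $\sum_j\EL(F_j;X)\le\EL(F;X)$ by (R1). It remains to observe that, by \eqref{eqn:GM} and Lemma \ref{lem:weight},
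\[
 \sup_te^{2t}\EL(F_j;Y_t)
 =\sup_{\pair{F_j}{\alpha}=1}\ \sup_t\frac{1}{e^{-2t}\EL(\alpha;Y_t)}
 =\sup_{\pair{F_j}{\alpha}=1}\frac1{Q_E(\alpha)}=w_j^{-2}.\qedhere
\]
\end{proof}

\section{Construction of boundary maps for measured foliations}\label{sec:boundary}

Let $\sigma\colon\T(S)\to\T(S')$ be holomorphic. In this section, we realize the functional \eqref{eqn:functional} by a measured foliation, and then we prove the concavity property.

\subsection{Proof of the first part of Theorem \ref{theorem:boundary}}
The map $\sigma$ sends slow paths to slow paths. The following proposition says that the end of the image depends only on the end of the path.

\begin{prop}\label{prop:realize}
Let $(X_t)$ be a slow path with end $F$, and let $E$ be the end of $(\sigma X_t)$. Then $Q_E=\varphi_\sigma(F)$.
\end{prop}
\begin{proof}
We have $\|Q_F\|_{X_t}\le e^{-2t}$. Hence $\varphi_\sigma(F)(\alpha)\le e^{-2t}\EL(\alpha;\sigma X_t)$ for all $t$, and $\varphi_\sigma(F)\le Q_E$. Conversely, for every $X$,
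\[
 e^{-2t}\EL(\alpha;\sigma X_t)\le e^{2d(X,X_t)-2t}\EL(\alpha;\sigma X).
\]
By \eqref{eqn:Busemann}, the limit of this inequality is $Q_E(\alpha)\le\|Q_F\|_X\EL(\alpha;\sigma X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:boundary}, except for \textup{(2)}]
Every $F$ is the end of a slow path: a ray if $F\neq0$, and a constant path otherwise. So $\Phi_\sigma$ exists by Proposition \ref{prop:realize}, which also gives the composition rule. It is unique by Lemma \ref{lem:weight}. It commutes with scaling and preserves $\preceq$ by \eqref{eqn:functional} and Lemma \ref{lem:weight}.

Let us prove (1). The end of any ray generated by $F$ lies between two positive multiples of $F$. Hence its image under $\Phi_\sigma$ is non-zero exactly when $\Phi_\sigma(F)\ne0$. By Propositions \ref{prop:end} and \ref{prop:realize}, (a) is equivalent to both forms of (b).

Assume (a), and let $G$ be a component of $\Phi_\sigma(F)$. By \eqref{eqn:GM}, \eqref{eqn:functional}, and the inequality $Q_F\le\pair F-^2$,
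\[
 \EL(G;\sigma X)\le\|Q_{\Phi_\sigma(F)}\|_{\sigma X}\le\|Q_F\|_X\le\EL(F;X).
\]
This is (c). Finally, (c) gives $\EL(G;\sigma X_t)\le e^{-2t}\EL(F;X_0)$, which implies (b) by \eqref{eqn:Ker}.
\end{proof}

\subsection{Polydisks and concavity}

\begin{thm}\label{thm:concave}
Let $F\in\MF(S)$ have $m\ge1$ components, and let $G\in\MF(S')$ be indecomposable. The function
\[
 g_G(u):=w_G(\Phi_\sigma(F^u))^{-2},\qquad u\in(0,\infty)^m,
\]
is non-decreasing and homogeneous of degree one. It is either identically infinite, or finite and concave.
\end{thm}

To prove this, we make the parameters $u_j$ complex. The idea of deforming a surface separately on the ergodic components of a foliation is taken from McMullen \cite{McM13}.

\begin{lem}\label{lem:polydisk}
For each $X$, the map $u\mapsto R(X,u)$ extends to a holomorphic map $P\colon\Hb^m\to\T(S)$.
\end{lem}
\begin{proof}
Let $q$ be the quadratic differential on $R(X,\mathbf 1)$ with horizontal foliation $\sum_jc_j(X)F_j$ and vertical foliation $H_{F,X}$. Write $x+i\eta$ for its natural coordinates. Distinct ergodic measures are mutually singular. So, up to a null set, the surface is a disjoint union of Borel sets $A_1,\dots,A_m$, saturated by horizontal leaves, such that the transverse measure $1_{A_j}|d\eta|$ represents $c_j(X)F_j$. If $F_j$ is a curve, then $A_j$ is its cylinder. Define
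\[
 P(\zeta):=\Big[\sum_j\frac{\zeta_j-1}{\zeta_j+1}\,1_{A_j}\,\frac{\bar q}{|q|}\Big].
\]
This map is holomorphic on $\Hb^m$.

Let $u$ be real, and put $f=\sum_ju_j^{-1}1_{A_j}$. In a small coordinate rectangle, $f$ is a function of $\eta$ alone. The map $x+i\eta\mapsto x+i\int f\,d\eta$ is bi-Lipschitz, and its Beltrami coefficient is $(1-f)/(1+f)$, which equals $(u_j-1)/(u_j+1)$ on $A_j$. These maps are therefore conformal charts for $P(u)$. Their transition maps have the form $z\mapsto\pm z+\mathrm{const}$, so they define a holomorphic quadratic differential on $P(u)$ with the same singularities as $q$. Its horizontal foliation is $f|d\eta|$ and its vertical foliation is $|dx|$. Comparing with \eqref{eqn:R}, we get $P(u)=R(X,u)$.
\end{proof}

\begin{lem}\label{lem:convex}
For every $\alpha\in\MF(S')$, the function $k_\alpha(u):=\varphi_\sigma(F^u)(\alpha)$ is convex on $(0,\infty)^m$.
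\end{lem}
\begin{proof}
For $0<s\le1$, the function $\psi_s(\zeta):=s\,\EL(\alpha;\sigma P(s\zeta))$ is plurisubharmonic on $\Hb^m$. By (R2) and Proposition \ref{prop:realize}, we have $\psi_s(u)\to k_\alpha(u)$ as $s\to0$ for real $u$. By \eqref{eqn:Ker},
\begin{equation}\label{eqn:Harnack}
 \psi_s(\zeta)\le e^{2\rho(\zeta,\zeta')}\psi_s(\zeta')\qquad(\zeta,\zeta'\in\Hb^m).
\end{equation}
So the family $(\psi_s)$ is locally bounded and equicontinuous. Along a sequence $s\to0$, it converges locally uniformly to a continuous plurisubharmonic function $\psi$. This function satisfies \eqref{eqn:Harnack} and agrees with $k_\alpha$ at real points.

Let $v\in\R^m$. We have $k_\alpha(ru)=k_\alpha(u)/r$ for $r>0$, and $e^{2\rho(u+iv,\,ru)}/r\to1$ as $r\to\infty$. Applying \eqref{eqn:Harnack} with $\zeta'=ru$, we obtain $\psi(u+iv)\le k_\alpha(u)$. Hence
\[
 k_\alpha(\re\zeta)=\sup_{v\in\R^m}\psi(\zeta+iv).
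\]
The left side is continuous and the right side is a supremum of plurisubharmonic functions, so this function is plurisubharmonic. A plurisubharmonic function on a tube domain that depends only on the real part is convex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:concave}]
Monotonicity and homogeneity follow from the corresponding properties of $\Phi_\sigma$. These properties also show that, up to scaling, the components of $\Phi_\sigma(F^u)$ do not depend on $u$. If $G$ is not proportional to any of them, then $g_G\equiv\infty$.

Otherwise, Lemma \ref{lem:Ivanov} gives a sequence $(\alpha_k)$, independent of $u$, such that $\pair G{\alpha_k}=1$ and the intersection numbers of $\alpha_k$ with the other components tend to zero. Then $\varphi_\sigma(F^u)(\alpha_k)\to1/g_G(u)$ for every $u$. By Lemma \ref{lem:convex}, the function $1/g_G$ is convex, so the set $\{g_G\ge1\}$ is convex. Given $u$ and $u'$, the point $(u+u')/(g_G(u)+g_G(u'))$ is a convex combination of $u/g_G(u)$ and $u'/g_G(u')$, and thus it lies in this set. Therefore $g_G(u+u')\ge g_G(u)+g_G(u')$. Together with homogeneity, this is concavity.
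\end{proof}

\section{Invariant horoballs and divergence of orbits}\label{sec:WD}

From now on, $\sigma$ is a holomorphic self-map of $\T$. We prove the inequality \eqref{eqn:Wolff} in Section \ref{subsec:Wolff} and the remaining statements of Theorem \ref{theorem:WD} in Section \ref{subsec:orbits}.

For $F=F_1+\dots+F_m\ne0$, we abbreviate $g_{F_j}$ to $g_j$. Propositions \ref{prop:short} and \ref{prop:realize} show that every slow path $(X_t)$ with end $F^u$ satisfies
\begin{equation}\label{eqn:twolimits}
 e^{2t}\EL(F;X_t)\nearrow\sum_ju_j,\qquad
 e^{2t}\EL(F;\sigma X_t)\nearrow\sum_jg_j(u).
\end{equation}

\subsection{The minimax identity}\label{subsec:Wolff}

\begin{prop}\label{prop:contractible}
For every $F\ne0$ and $\kappa>0$, the open set
\[
 V_F:=\{X\in\T:\EL(F;\sigma X)>\kappa\,\EL(F;X)\}
\]
is empty or weakly contractible.
\end{prop}
\begin{proof}
Let
\[
 U:=\Big\{u\in(0,\infty)^m:\sum_jg_j(u)>\kappa\sum_ju_j\Big\}.
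\]
By Theorem \ref{thm:concave}, the function $\sum_jg_j$ is concave or identically infinite. In both cases $U$ is convex.

For $t\ge0$, write $R_t(X,u):=R(X,e^{-2t}u)$ and define
\[
 O_t:=\Big\{(X,u)\in\T\times(0,\infty)^m:\ e^{2t}\EL\big(F;\sigma R_t(X,u)\big)>\kappa\sum_ju_j\Big\}.
\]
These sets are open. By (R2) and \eqref{eqn:twolimits}, they increase with $t$, their union is $\T\times U$, and $R_t(O_t)\subset V_F$. By (R1), for $X\in V_F$ we have $(X,c(X))\in O_0$ and $R_0(X,c(X))=X$.

Let $f$ be a continuous map from a sphere of any dimension $\ge0$ to $V_F$. Then $\tilde f:=(f,c\circ f)$ takes values in $O_0\subset\T\times U$. Since $\T\times U$ is contractible, $\tilde f$ extends over the closed ball. By compactness, the extension takes values in $O_t$ for some $t$. Hence $R_t\circ\tilde f$ is null-homotopic in $V_F$. The maps $R_s\circ\tilde f$, $0\le s\le t$, form a homotopy in $V_F$ from $f$ to $R_t\circ\tilde f$.
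\end{proof}

\begin{lem}[Continuous selection]\label{lem:selection}
Let $W\subset\PMF\times\T$ be an open set whose fibers over $\PMF$ are non-empty and weakly contractible. Then $W$ contains the graph of a continuous map $\PMF\to\T$.
\end{lem}
\begin{proof}
The projection $W\to\PMF$ is the restriction of a fibration to an open set, so it is a Serre microfibration. A Serre microfibration with weakly contractible fibers is a Serre fibration \cite[Lemma 2.2]{Wei05}. A Serre fibration with weakly contractible fibers over a CW complex has a section.
\end{proof}

\begin{proof}[Proof of the inequality \eqref{eqn:Wolff} in Theorem \ref{theorem:WD}]
Take $\kappa=e^{-2\delta}$. We have to show that some $V_F$ is empty. Suppose that none is. The set $V_F$ depends only on $[F]$, and $\{([F],X):X\in V_F\}$ is open. By Proposition \ref{prop:contractible} and Lemma \ref{lem:selection}, there is a continuous map $s\colon\PMF\to\T$ with $s([F])\in V_F$ for all $F$.

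Since $\sigma$ has no fixed point, the direction $D(X)$ from $X$ to $\sigma X$ defines a continuous map $D\colon\T\to\PMF$ (Lemma \ref{lem:direction}). The self-map $D\circ s$ of the sphere $\PMF$ factors through the contractible space $\T$. It is therefore not homotopic to the antipodal map, and so it has a fixed point $[F]$. For $X=s([F])$, the point $\sigma X$ lies on the ray generated by $F$ from $X$. Hence
\[
 \EL(F;\sigma X)=e^{-2d(X,\sigma X)}\EL(F;X)\le\kappa\,\EL(F;X),
\]
which contradicts $X\in V_F$.
\end{proof}

\subsection{Orbits}\label{subsec:orbits}
The following proposition may be known to experts. Its proof adapts Fenchel's argument for finite cyclic groups of mapping classes \cite{Fen48}.

\begin{prop}\label{prop:bounded}
If some orbit of $\sigma$ returns to a compact set infinitely often, then $\sigma$ has a fixed point.
\end{prop}
\begin{proof}
The manifold $\T$ is complete hyperbolic, hence taut. We use the structure theorem for a holomorphic self-map of a taut manifold whose iterates are not compactly divergent \cite[Section 1]{Aba91}. It gives a holomorphic retraction of $\T$ onto a closed submanifold $M$ such that $\sigma|_M$ is an automorphism of $M$. Moreover, the limits of the iterates of $\sigma|_M$ form a compact abelian Lie group $\Gamma$ that contains $\sigma|_M$. The elements of $\Gamma$ are $1$-Lipschitz for $d$.

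Call a subset of $\T$ \emph{convex} if it contains the geodesic segment between any two of its points. Non-empty convex sets are contractible. Since geodesics are unique, the fixed set of a $1$-Lipschitz self-map of a convex set is convex. In particular, $M$ is convex.

Choose a non-empty closed convex $\Gamma$-invariant submanifold $M'\subset M$ of least dimension. Suppose that $\Gamma$ acts non-trivially on $M'$. The quotient of $\Gamma$ by the kernel of this action is a non-trivial compact Lie group, so it contains an element $h$ of prime order. A non-trivial finite cyclic group cannot act freely on a contractible manifold. Hence the fixed set of $h$ in $M'$ is a non-empty closed convex submanifold. It is $\Gamma$-invariant because $\Gamma$ is abelian, and it has smaller dimension because $M'$ is connected and $h$ is not the identity. This contradicts the choice of $M'$. Thus $\sigma$ fixes $M'$ pointwise.
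\end{proof}

\begin{lem}\label{lem:axis}
Suppose that $F\ne0$ satisfies \eqref{eqn:Wolff} and that $d(X,\sigma X)=\delta$, where $\delta=0$ is allowed. Then the ray $(X_t)$ generated by $F$ from $X$ satisfies $\sigma X_t=X_{t+\delta}$ for all $t\ge0$.
\end{lem}
\begin{proof}
We have $d(X,\sigma X_t)\le\delta+t$ and $\EL(F;\sigma X_t)\le e^{-2(\delta+t)}\EL(F;X)$. By \eqref{eqn:Ker}, both are equalities. Now apply Lemma \ref{lem:direction}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:WD}-\textup{(1,2,3,4)}]
(1) The orbit leaves every compact set by Proposition \ref{prop:bounded}. Suppose that a subsequence converges to $[G]$ in the Thurston compactification. Then $\epsilon_k\,\ell(-;\sigma^kX)\to\pair G-$ on $\MF$ along this subsequence, for some $\epsilon_k\to0$. Using the hyperbolic metric in the definition of extremal length, we get
\[
 \ell(F;\sigma^kX)^2\le2\pi|\chi(S)|\,\EL(F;\sigma^kX)\le2\pi|\chi(S)|\,\EL(F;X).
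\]
Hence $\pair GF=0$.

(2) By \eqref{eqn:Wolff} and \eqref{eqn:Ker}, we have $d(X,\sigma^kX)\ge k\delta$. On the other hand, $d(X,\sigma^kX)\le2d(X,Y)+k\,d(Y,\sigma Y)$ for every $Y$.

(3) By \eqref{eqn:GM}, \eqref{eqn:Wolff} and \eqref{eqn:Ker},
\[
 e^{2k\delta}\frac{\pair F\alpha^2}{\EL(F;X)}\le\EL(\alpha;\sigma^kX)\le e^{2d(X,\sigma^kX)}\EL(\alpha;X).
\]
The statement now follows from (2).

(4) Here $\delta>0$, since $\sigma$ has no fixed point. Parametrize the Teichm\"uller disk by a holomorphic map $\tau\colon\Hb\to\T$ with $\tau(e^{2t})=X_t$. By Lemma \ref{lem:axis}, we have $\sigma\tau(\zeta)=\tau(e^{2\delta}\zeta)$ for real $\zeta\ge1$. By the identity theorem, this holds on all of $\Hb$.
\end{proof}

\section{Obstructions and fixed points}\label{sec:obstruction}

In this section, we prove Theorem \ref{theorem:obstruction}. The main step compares invariant horoballs with the action of $\Phi_\sigma$.

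\begin{prop}\label{prop:eigen}
For $\lambda>0$, the following are equivalent.
\begin{enumerate}
\item There is $F\ne0$ with $\EL(F;\sigma X)\le\lambda^{-2}\EL(F;X)$ for all $X\in\T$.
\item There is $F\ne0$ with $\Phi_\sigma(F)\succeq\lambda F$.
\end{enumerate}
\end{prop}
The foliations in (1) and (2) need not be the same.
\begin{proof}
(1)$\Rightarrow$(2): We use the standard perturbation argument of nonlinear Perron--Frobenius theory. Let $F=F_1+\dots+F_m$ be as in (1). By \eqref{eqn:twolimits},
\begin{equation}\label{eqn:sum}
 \sum_jg_j(u)\le\lambda^{-2}\sum_ju_j\qquad\text{for all }u.
\end{equation}
For $y\in[0,\infty)^m$, put $F(y):=\sum_j\sqrt{y_j}\,F_j$ and $h_j(y):=w_{F_j}(\Phi_\sigma(F(y)))^2$. If $y$ is positive and $u_j=1/y_j$, then $h_j(y)=1/g_j(u)$. The map $h=(h_j)$ is monotone and homogeneous. So it is continuous and bounded on the open simplex $\Delta=\{y>0:\sum_jy_j=1\}$.

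Fix $\epsilon>0$. After normalization, $y\mapsto h(y)+\epsilon\mathbf 1$ sends $\Delta$ into a compact convex subset of $\Delta$. By Brouwer's theorem, $h(y^\epsilon)+\epsilon\mathbf 1=\theta y^\epsilon$ for some $y^\epsilon\in\Delta$ and $\theta>0$. The inequality \eqref{eqn:sum} at $u_j=1/y^\epsilon_j$ gives $\theta\ge\lambda^2$. Hence
\[
 \varphi_\sigma(F(y^\epsilon))\ge\sum_j(\lambda^2y^\epsilon_j-\epsilon)\pair{F_j}{-}^2.
\]
Let $y\ne0$ be an accumulation point of $y^\epsilon$ as $\epsilon\to0$. For each $\alpha$, the function $y\mapsto\varphi_\sigma(F(y))(\alpha)$ is upper semi-continuous on $[0,\infty)^m$, since \eqref{eqn:functional} presents it as an infimum of continuous functions. Therefore $\varphi_\sigma(F(y))\ge\lambda^2Q_{F(y)}$, that is, $\Phi_\sigma(F(y))\succeq\lambda F(y)$.

(2)$\Rightarrow$(1): Let $F=F_1+\dots+F_m$ be as in (2). Then $g_j(\mathbf 1)\le\lambda^{-2}$, so all $g_j$ are finite and concave. If $u_j$ is the largest coordinate of $u$, then $g_j(u)\le u_jg_j(\mathbf 1)\le\lambda^{-2}u_j$. Thus the convex set
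\[
 \{v\in\R^m:\ v\le\lambda^2g(u)-u\ \text{ for some }u\in(0,\infty)^m\}
\]
does not meet the open positive orthant. A separating hyperplane gives a non-zero vector $b\ge0$ with
\[
 \sum_jb_jg_j(u)\le\lambda^{-2}\sum_jb_ju_j\qquad\text{for all }u.
\]
For $\epsilon\ge0$, put $G_\epsilon:=\sum_j\sqrt{b_j+\epsilon}\,F_j$. Fix $X$ and $\epsilon>0$. The ray generated by $G_\epsilon$ from $X$ has end $F^u$ for some $u$. Applying Proposition \ref{prop:short} to this ray and to its image, we obtain
\[
 \EL(G_0;\sigma X)\le\sum_jb_jg_j(u)\le\lambda^{-2}\sum_j(b_j+\epsilon)u_j=\lambda^{-2}\EL(G_\epsilon;X).
\]
Letting $\epsilon\to0$ shows that $G_0$ satisfies (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:obstruction}]
The equivalence of (2) and (3) is Proposition \ref{prop:eigen} with $\lambda=1$.

If $\sigma$ has a fixed point and (2) fails, then Lemma \ref{lem:axis} with $\delta=0$ gives a whole ray of fixed points. So (1) implies (2).

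Suppose that (1) fails. If $\sigma$ has no fixed point, then $\Phi_\sigma(F)\succeq e^\delta F$ for some $F\ne0$, by Theorem \ref{theorem:WD} and Proposition \ref{prop:eigen}. If $\sigma$ has two fixed points, then it fixes the segment between them. By the identity theorem, it fixes the Teichm\"uller disk containing this segment. The end $F$ of a ray in this disk satisfies $\Phi_\sigma(F)=F=e^\delta F$. In both cases (3) fails.

Finally, if $\Phi_\sigma(F)\succeq\lambda F$ for some $F\ne0$, then Proposition \ref{prop:eigen} and \eqref{eqn:Ker} give $d(X,\sigma X)\ge\log\lambda$ for all $X$. Hence $\lambda\le e^\delta$.
\end{proof}

\section{Orbits with large limit sets}\label{sec:example}

In this section, we prove Theorem \ref{theorem:example}. We construct a holomorphic half-plane in $\T$ along which $\gamma$ is pinched while the rest of the surface is twisted and untwisted about one curve after another. We then map $\T$ to this half-plane by a period, as in Kra's construction \cite{Kra81}.

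\subsection{Construction of the map}
Fix a base surface and a closed annulus $A$ in it with core $\gamma$. Let $z=x+i\eta\in\mathbb C/\mathbb Z$, $0\le\eta\le h$, be a conformal coordinate on $A$. For $\zeta\in\Hb$, let $\mu(\zeta)$ be the Beltrami differential equal to $\frac{1-\zeta}{1+\zeta}\frac{d\bar z}{dz}$ on $A$ and to $0$ elsewhere. It comes from the map $x+i\eta\mapsto x+i\zeta\eta$, so it gives $A$ the modulus $h\re\zeta$.

Let $\mathcal C$ be the set of essential simple closed curves that are disjoint from $\gamma$ and not homotopic to it. These curves fill $S\setminus\gamma$. Choose $\alpha_j\in\mathcal C$ for odd $j\ge1$ so that each element of $\mathcal C$ occurs infinitely often. Choose integers $N_j\ge2$ with $N_{j+1}\ge N_j^4$.

For even $j$, let $\phi_j$ be the identity. For odd $j$, let $\phi_j$ be the $N_j$-th power of the Dehn twist about $\alpha_j$, represented by an affine shear of an annulus disjoint from $A$. Its dilatation is $O(N_j^2)$, with a constant depending on $\alpha_j$. We take $N_j$ so large that this dilatation is at most $N_j^3$. Then the Beltrami differential $\nu_j$ of $\phi_j$ satisfies $1-\|\nu_j\|_\infty\ge N_j^{-3}$. Put
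\[
 r_j:=N_j^8,\qquad Z_j:=[\mu(r_j)],\qquad Y_j:=[\mu(r_j)+\nu_j].
\]
The hyperbolic and extremal lengths of a curve $\beta$ on $Y_j$ are those of $\phi_j(\beta)$ on $Z_j$.

\begin{lem}\label{lem:halfplane}
There is a holomorphic map $\iota\colon\Hb\to\T$ such that $\EL(\gamma;\iota(\zeta))\le1/(h\re\zeta)$ and $d(\iota(r_j),Y_j)\to0$.
\end{lem}
\begin{proof}
Define
\[
 a_j(\zeta):=\frac{\zeta}{\zeta+r_j^2},\qquad b_j(\zeta):=\frac{r_j^2}{\zeta+r_j^2},\qquad p_j:=b_j^2\prod_{i<j}a_i^2.
\]
On $\Hb$ we have $|a_j|^2+|b_j|^2<1$. By telescoping, $\sum_{j>J}|p_j|\le\prod_{i\le J}|a_i|^2$. Hence $\sum_j|p_j|$ converges locally uniformly, and its sum is at most $|a_1|^2+|b_1|^2<1$. So $\nu(\zeta):=\sum_jp_j(\zeta)\nu_j$ is a holomorphic family of Beltrami differentials of norm less than one, vanishing on $A$. We set $\iota(\zeta):=[\mu(\zeta)+\nu(\zeta)]$. The bound on $\EL(\gamma;-)$ follows from the modulus of $A$.

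Since $\sum_{i<j}r_i^2\le2r_j^{1/2}$, we have
\[
 p_j(r_j)\ge1-\frac2{r_j}-2\sum_{i<j}\frac{r_i^2}{r_j}\ge1-6N_j^{-4}.
\]
Thus $\|\nu(r_j)-\nu_j\|_\infty\le12N_j^{-4}$, which is $o(1-\|\nu_j\|_\infty)$. It follows that $d(\iota(r_j),Y_j)\to0$.
\end{proof}

Choose a symplectic basis of $H_1(S;\mathbb Z)$ whose first $a$-cycle is $\gamma$, and let $\gamma^*$ be the dual $b$-cycle. Let $\omega_X$ be the holomorphic $1$-form on $X$ with $a$-periods $(1,0,\dots,0)$. The function $\Omega(X):=-i\int_{\gamma^*}\omega_X$ is holomorphic on $\T$. By the bilinear relations, $\re\Omega(X)$ is the area of the metric $|\omega_X|$. Every curve homotopic to $\gamma$ has length at least one in this metric, so
\begin{equation}\label{eqn:period}
 \re\Omega(X)\ge1/\EL(\gamma;X).
\end{equation}
We define
\[
 \sigma(X):=\iota\big(2\Omega(X)/h\big).
\]
By Lemma \ref{lem:halfplane} and \eqref{eqn:period}, we have $\EL(\gamma;\sigma X)\le\frac12\EL(\gamma;X)$. In particular, $\delta>0$.

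\subsection{Proof of Theorem \ref{theorem:example}}
Fix $X\in\T$. We can write $\sigma^kX=\iota(\zeta_k)$ for $k\ge1$, where $(\zeta_k)$ is an orbit of the holomorphic self-map $2(\Omega\circ\iota)/h$ of $\Hb$. By Lemma \ref{lem:halfplane} and \eqref{eqn:period}, we have $\re\zeta_{k+1}\ge2\re\zeta_k$. By the Schwarz lemma, $\rho(\zeta_k,\zeta_{k+1})$ is bounded, so $|\zeta_{k+1}-\zeta_k|=O(\re\zeta_k)$. Summing a geometric series gives $|\im\zeta_k|=O(\re\zeta_k)$. Thus $(\zeta_k)$ passes within a bounded distance of every large real number. We obtain indices $k_j\to\infty$ with
\begin{equation}\label{eqn:visits}
 d(\sigma^{k_j}X,Y_j)=O(1),\qquad k_j\le8\log_2N_j+O(1).
\end{equation}
By \eqref{eqn:Ker} and Wolpert's inequality, both extremal and hyperbolic lengths on $\sigma^{k_j}X$ are comparable to those on $Y_j$, uniformly in $j$ and in the curve.

We need two estimates on $Z_j$. First, each $\beta\in\mathcal C$ has bounded extremal length on $Z_j$, and hence bounded hyperbolic length, since it is the core of a fixed annulus disjoint from $A$. Second, every simple closed curve $\beta$ satisfies
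\begin{equation}\label{eqn:log}
 \ell(\beta;Z_j)=O(\log r_j)=o(N_j).
\end{equation}
Indeed, the complement of $A$, together with the two end portions of modulus $2$ of the stretched annulus, is a Riemann surface independent of $j$. We represent $\beta$ by fixed arcs in this surface and by straight arcs in the stretched annulus that avoid its end portions of modulus $1$. By the Schwarz lemma, the former have bounded length, and the latter have length $O(\log r_j)$.

\begin{proof}[Proof of \textup{(2)}]
Let $\alpha\in\mathcal C$, and consider the odd $j$ with $\alpha_j=\alpha$. For every curve $\beta$,
\[
 \ell(\beta;Y_j)\le\ell(\beta;Z_j)+N_j\pair\alpha\beta\,\ell(\alpha;Z_j)\le N_j\big(C\pair\alpha\beta+o(1)\big)
\]
by \eqref{eqn:log}, where $C$ does not depend on $\beta$. If $\beta\in\mathcal C$ crosses $\alpha$, then $\pair{\phi_j(\beta)}{\beta}=N_j\pair\alpha\beta^2$, while $\beta$ has bounded length on $Z_j$. The collar lemma and \eqref{eqn:GM} then give $c>0$ with
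\begin{equation}\label{eqn:lower}
 \ell(\beta;Y_j)\ge cN_j,\qquad\EL(\beta;Y_j)\ge cN_j^2.
\end{equation}
Such a $\beta$ exists. Hence every accumulation point $[G]$ of these points $\sigma^{k_j}X$ satisfies $\pair G-\le C'\pair\alpha-$ for some $C'$. By Lemma \ref{lem:weight}, we get $[G]=[\alpha]$.

For even $j$, we have $Y_j=Z_j$, so every curve in $\mathcal C$ has bounded length on $\sigma^{k_j}X$. An accumulation point of this subsequence has zero intersection number with all of $\mathcal C$. It is therefore $[\gamma]$.
\end{proof}

\begin{proof}[Proof of \textup{(1)}]
By Theorem \ref{theorem:WD}, some non-zero $F$ satisfies \eqref{eqn:Wolff}. By (2) and Theorem \ref{theorem:WD}-(1), any such $F$ has zero intersection number with all of $\mathcal C$. So it is a multiple of $\gamma$.
\end{proof}

\begin{proof}[Proof of \textup{(3)}]
Let $\beta\in\mathcal C$. The numbers $\EL(\beta;\sigma^{k_j}X)$ are bounded for even $j$, so
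\[
 \liminf_{k\to\infty}\EL(\beta;\sigma^kX)^{1/k}\le1.
\]
Choose $\alpha\in\mathcal C$ crossing $\beta$. For the odd $j$ with $\alpha_j=\alpha$, the estimates \eqref{eqn:visits} and \eqref{eqn:lower} give $\EL(\beta;\sigma^{k_j}X)\ge c'\,2^{k_j/4}$ with $c'>0$. Therefore
\[
 \limsup_{k\to\infty}\EL(\beta;\sigma^kX)^{1/k}\ge2^{1/4}.\qedhere
\]
\end{proof}

\begin{thebibliography}{McM13}

\bibitem[Aba88]{Aba88} M. Abate, \emph{Horospheres and iterates of holomorphic maps}, Math. Z. 198 (1988), 225--238.

\bibitem[Aba91]{Aba91} M. Abate, \emph{Iteration theory, compactly divergent sequences and commuting holomorphic maps}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 18 (1991), 167--191.

\bibitem[Ber78]{Ber78} L. Bers, \emph{An extremal problem for quasiconformal mappings and a theorem by Thurston}, Acta Math. 141 (1978), 73--98.

\bibitem[DH93]{DH93} A. Douady and J. H. Hubbard, \emph{A proof of Thurston's topological characterization of rational functions}, Acta Math. 171 (1993), 263--297.

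\bibitem[Fen48]{Fen48} W. Fenchel, \emph{Estensioni di gruppi discontinui e trasformazioni periodiche delle superficie}, Atti Accad. Naz. Lincei Rend. (8) 5 (1948), 326--329.

\bibitem[Gar84]{Gar84} F. P. Gardiner, \emph{Measured foliations and the minimal norm property for quadratic differentials}, Acta Math. 152 (1984), 57--76.

\bibitem[GK20]{GK20} S. Gou\"ezel and A. Karlsson, \emph{Subadditive and multiplicative ergodic theorems}, J. Eur. Math. Soc. 22 (2020), 1893--1915.

\bibitem[GM91]{GM91} F. P. Gardiner and H. Masur, \emph{Extremal length geometry of Teichm\"uller space}, Complex Variables Theory Appl. 16 (1991), 209--237.

\bibitem[GV12]{GV12} S. Gaubert and G. Vigeral, \emph{A maximin characterisation of the escape rate of non-expansive mappings in metrically convex spaces}, Math. Proc. Cambridge Philos. Soc. 152 (2012), 341--363.

\bibitem[HM79]{HM79} J. Hubbard and H. Masur, \emph{Quadratic differentials and foliations}, Acta Math. 142 (1979), 221--274.

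\bibitem[HSS09]{HSS09} J. Hubbard, D. Schleicher, and M. Shishikura, \emph{Exponential Thurston maps and limits of quadratic differentials}, J. Amer. Math. Soc. 22 (2009), 77--117.

\bibitem[Iva01]{Iva01} N. V. Ivanov, \emph{Isometries of Teichm\"uller spaces from the point of view of Mostow rigidity}, in Topology, ergodic theory, real algebraic geometry, Amer. Math. Soc. Transl. Ser. 2, vol. 202, 2001, 131--149.

\bibitem[Kar14]{Kar14} A. Karlsson, \emph{Two extensions of Thurston's spectral theorem for surface diffeomorphisms}, Bull. Lond. Math. Soc. 46 (2014), 217--226.

\bibitem[Kar23]{Kar23} A. Karlsson, \emph{The stars at infinity in several complex variables}, arXiv:2302.12671.

\bibitem[Ker80]{Ker80} S. P. Kerckhoff, \emph{The asymptotic geometry of Teichm\"uller space}, Topology 19 (1980), 23--41.

\bibitem[KP26]{KP26} J. Kahn and I. Park, \emph{Puncture-forgetting maps for measured foliations and applications in Teichm\"uller space and complex dynamics}, arXiv:2607.27552.

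\bibitem[Kra81]{Kra81} I. Kra, \emph{The Carath\'eodory metric on abelian Teichm\"uller disks}, J. Analyse Math. 40 (1981), 129--143.

\bibitem[LQ25]{LQ25} Z. Lyu and Y. Qi, \emph{The asymptoticity of extremal length in Teichm\"uller space}, preprint, 2025.

\bibitem[LS17]{LS17} L. Liu and W. Su, \emph{Variation of extremal length functions on Teichm\"uller space}, Int. Math. Res. Not. IMRN (2017), no. 21, 6411--6443.

\bibitem[Mar18]{Mar18} V. Markovic, \emph{Carath\'eodory's metrics on Teichm\"uller spaces and L-shaped pillowcases}, Duke Math. J. 167 (2018), 497--535.

\bibitem[Mas75]{Mas75} H. Masur, \emph{On a class of geodesics in Teichm\"uller space}, Ann. of Math. (2) 102 (1975), 205--221.

\bibitem[McM90]{McM90} C. McMullen, \emph{Iteration on Teichm\"uller space}, Invent. Math. 99 (1990), 425--454.

\bibitem[McM13]{McM13} C. McMullen, \emph{Diophantine and ergodic foliations on surfaces}, J. Topol. 6 (2013), 349--360.

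\bibitem[Miy17]{Miy17} H. Miyachi, \emph{Extremal length functions are log-plurisubharmonic}, in In the tradition of Ahlfors--Bers, VII, Contemp. Math., vol. 696, 2017, 225--250.

\bibitem[Roy71]{Roy71} H. L. Royden, \emph{Automorphisms and isometries of Teichm\"uller space}, in Advances in the theory of Riemann surfaces, Ann. of Math. Stud., vol. 66, 1971, 369--383.

\bibitem[Sel12]{Sel12} N. Selinger, \emph{Thurston's pullback map on the augmented Teichm\"uller space and applications}, Invent. Math. 189 (2012), 111--142.

\bibitem[Thu88]{Thu88} W. P. Thurston, \emph{On the geometry and dynamics of diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. (N.S.) 19 (1988), 417--431.

\bibitem[vS26]{vS26} S. van Strien, \emph{The Thurston algorithm for general entire maps on the complex plane: Existence and uniqueness}, arXiv:2611.27925.

\bibitem[Wal14]{Wal14} C. Walsh, \emph{The horoboundary and isometry group of Thurston's Lipschitz metric}, in Handbook of Teichm\"uller theory, Vol. IV, Eur. Math. Soc., 2014, 327--353.

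\bibitem[Wal19]{Wal19} C. Walsh, \emph{The asymptotic geometry of the Teichm\"uller metric}, Geom. Dedicata 200 (2019), 115--152.

\bibitem[Wei05]{Wei05} M. Weiss, \emph{What does the classifying space of a category classify?}, Homology Homotopy Appl. 7 (2005), 185--195.

\end{thebibliography}
\end{document}
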